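\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Pee}{\mathbb P}
\newcommand{\Cee}{\mathbb C}
\newcommand{\Oh}{\mathcal O}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{Interpolation for curves with fixed complex structure in $\Pee^r$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A dimension count tells how many incidence conditions a family of curves ought to satisfy. It does not tell whether any curve satisfies them. For curves of degree $d$ and genus $g$ in $\Pee^r$ this question has two versions, according as the complex structure is left free or is prescribed. We work over $\Cee$, take $r\ge2$ and $g\ge2$ unless otherwise stated, and put
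\[
\nu=(r+1)d-r(g-1),\qquad \rho=\nu-r(r+2).
\]
A general curve $C$ of genus $g$ has nondegenerate maps of degree $d$ to $\Pee^r$ exactly when $\rho\ge0$, and they depend on $\nu$ parameters. So one expects to pass a copy of $C$ through $n$ general points when $(r-1)n\le\nu$. In the plane this allows $3d-2(g-1)$ points, and the number of resulting curves is the integer $N_{g,d}$ studied by Katz, Qin and Ruan \cite{KQR}.

We prove that the expectation is correct in every genus, degree and dimension. We allow arbitrary linear spaces, and both kinds of conditions that occur in the mixed invariants of Ruan and Tian \cite{RT}.

\begin{theorem}\label{main}
Let $C$ be a general curve of genus $g$, and let $y_1,\dots,y_k$ be general points of $C$. Let $\Lambda_1,\dots,\Lambda_n,\Pi_1,\dots,\Pi_k$ be general nonempty proper linear subspaces of $\Pee^r$ of given dimensions. There is a nondegenerate map $f:C\to\Pee^r$ of degree $d$ such that $f(C)$ meets every $\Lambda_i$ and $f(y_j)\in\Pi_j$ for every $j$ if and only if $\rho\ge0$ and
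\begin{equation}\label{ineq}
\sum_{i=1}^n(\codim\Lambda_i-1)+\sum_{j=1}^k\codim\Pi_j\le(r+1)d-r(g-1).
\end{equation}
\end{theorem}

Thus all the enumerative numbers defined by equality in \eqref{ineq} are positive when $\rho\ge0$. When solutions move, one may ask whether they form a single family. We answer this for fixed and for varying complex structure. Recall that for $\rho\ge0$ the pairs $(C,f)$ with $f$ nondegenerate have a unique component dominating $\mathfrak M_g$. Its members are called Brill--Noether curves.

\begin{theorem}\label{irr}
Assume $\rho\ge r+1$, and let $q_1,\dots,q_n\in\Pee^r$ be general.
\begin{enumerate}
\item[(a)] If $C$ is general and $(r-1)n<\nu$, then the tuples $(f,p_1,\dots,p_n)$, with $f:C\to\Pee^r$ nondegenerate of degree $d$ and $f(p_i)=q_i$, form an irreducible variety.
\item[(b)] The same holds when $(C,f)$ ranges over all Brill--Noether curves, provided that $(r-1)n<\nu+3g-3$ and $(d-1,g,r)$ is not one of
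\begin{equation}\label{exc}
(5,2,3),\quad(6,4,3),\quad(6,2,4),\quad(7,2,5),\quad(10,6,5).
\end{equation}
\end{enumerate}
\end{theorem}

Theorem \ref{main} can fail for a special complex structure. This does not happen when the degree or the dimension is large.

\begin{theorem}\label{every}
Let $C$ be any smooth curve of genus $g$, and let $d\ge g+r$. Assume that $r\ge g+4$ or that $2d\ge r(g+5)-6$. If $\sum(\codim\Lambda_i-1)\le\nu$, then some nondegenerate map $C\to\Pee^r$ of degree $d$ meets the general linear spaces $\Lambda_1,\dots,\Lambda_n$.
\end{theorem}

The numbers themselves have been computed in low genus. Genus one is due to Pandharipande \cite{Pa} and Ionel \cite{Io}. The genus two calculation of \cite{KQR} was completed by Zinger \cite{Z1}, who also treated genus two in $\Pee^3$ \cite{Z2} and genus three in $\Pee^2$ \cite{Z3}. The composition law computes the Ruan--Tian invariants in every genus, but these include contributions of degenerate maps, so their positivity does not produce a curve. We do not give a formula for the enumerative numbers here.

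For plane curves and $k=0$, existence is elementary, since a point imposes a single condition. For $r\ge3$ it is the interpolation problem. With varying complex structure, that problem was solved for nonspecial curves by Atanasov, Larson and Yang \cite{ALY}, and in general by Larson and Vogt \cite{LV}. The triples \eqref{exc} are the exceptions they found for normal bundles. At the other extreme, Larson \cite{La} treated the case where both $C$ and the preimages of all the points are prescribed; see \cite{CL} for recent analogues in genus zero on blow-ups. The problem of \cite{KQR} lies between the two, since $C$ is prescribed and the preimages are free. It has no exceptional triples.

Our approach rests on the observation that, once the complex structure is fixed, attaching a line can be made to add very few parameters. A line carrying one new marked point adds two parameters beyond those needed for that point, and a secant line adds one. Their independence can be checked by the residue theorem. This reduces the problem to linearly normal curves of genus two and to the case $\rho=0$. The latter degenerates to elliptic normal curves, and the Gale transform then handles genus one and two together. For Theorem \ref{irr} we break off a line through two of the given points and let the points slide on it.

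In section 2 the three theorems are proved. The proofs quote lemmas on linearly normal curves and on attaching lines, which are established in section 3.

\section{Proof of the theorems}

We begin with notation. Let $\Pee^r$ be the space of lines in $U=\Cee^{r+1}$, let $T$ be its tangent bundle, and put $\mathfrak g=H^0(T)=\mathfrak{pgl}_{r+1}$. For a smooth curve $C$, let $M_C(d)$ be the scheme of nondegenerate maps $C\to\Pee^r$ of degree $d$. Let $M^\circ_C(d)$ be the open subset where $f^*\Oh(1)$ is nonspecial. For any $C$ and any $d\ge g+r$, the scheme $M_C^\circ(d)$ is smooth and irreducible of dimension $\nu$, and its members have $H^1(f^*T)=0$.

We use the following facts of Brill--Noether theory \cite{GH,Gi,FL,EH2}. For general $C$, the scheme $M_C(d)$ is nonempty exactly when $\rho\ge0$. All its members have $H^1(f^*T)=0$, so it is smooth of dimension $\nu$. It is irreducible when $\rho>0$. As recalled above, for $\rho\ge0$ there is just one component of pairs $(C,f)$ dominating $\mathfrak M_g$. Any nondegenerate map with $H^1(f^*T)=0$ belongs to it, because such a map extends over every deformation of its domain.

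A \emph{marking} of $f$ of length $n$ is a tuple $p=(p_1,\dots,p_n)$ of distinct points of $C$ at which $df\ne0$. Put $N_i=T_{f(p_i)}/df(T_{p_i}C)$, and define a vector bundle $E=E(f,p)$ by
\begin{equation}\label{seq}
0\longrightarrow E\longrightarrow f^*T\longrightarrow\bigoplus_{i=1}^nN_i\longrightarrow0 .
\end{equation}
Then $\chi(E)=\nu-(r-1)n$. If $H^1(f^*T)=0$, then $H^0(E)$ and $H^1(E)$ are the kernel and cokernel of the differential at $(f,p)$ of
\[
\ev:M_C(d)\times C^n\longrightarrow(\Pee^r)^n .
\]
We say that $(f,p)$ has \emph{maximal rank} if $H^1(f^*T)=0$ and one of $H^0(E)$, $H^1(E)$ vanishes. This is an open condition in families. Note that $H^1(E)=0$ persists when a marked point is dropped, and that $H^0(E)=0$ persists when one is added.

\begin{proposition}\label{rank}
Let $\rho\ge0$. A general Brill--Noether curve with a general marking of any length has maximal rank.
\end{proposition}

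\begin{proof}
By irreducibility it suffices to give one example for each $(d,g,n)$. There are three cases:
\begin{enumerate}
\item[(i)] $g=2$;
\item[(ii)] $\rho=0$;
\item[(iii)] $g\ge3$ and $\rho>0$.
\end{enumerate}

In case (i) we have $d\ge r+2$. Lemma \ref{base}(b) gives the examples with $d=r+2$, and there is nothing to prove when $n=0$. Lemma \ref{one} passes from $(d-1,n-1)$ to $(d,n)$, so it gives all the others.

Next consider case (ii). Here $(r+1)(d-r)=rg$ and $g\ge3$. Let $X_0$ be the stable curve formed by a smooth rational curve $R$ and $g$ elliptic tails. Choose a one-parameter smoothing whose smooth fibers $C_t$ satisfy the Brill--Noether facts above. After a finite base change, choose a family of maps $f_t\in M_{C_t}(d)$.

By the theory of limit linear series \cite{EH1}, each component of $X_0$ acquires a $g^r_d$, called its aspect, with two properties. First, after composing the $f_t$ with suitable projective transformations, they converge on that component to the map defined by the aspect, away from nodes and base points. Second, if $a_0<\dots<a_r$ and $b_0<\dots<b_r$ are the vanishing orders of the two aspects at a node, then $a_i+b_{r-i}\ge d$.

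Let $a$ refer to a tail $Y$ attached at $x$, and let $b$ refer to $R$. A line bundle of degree one on $Y$ has only one section, so $a_{r-1}\le d-2$. Hence $b_i\ge i+1$ for $i\ge1$, and the aspect on $R$ has ramification weight at least $r$ at each of the $g$ nodes. By the Pl\"ucker formula its total weight is $(r+1)(d-r)=rg$. Therefore $b_r=r+1$ and $a_0\ge d-r-1$. So the aspect on $Y$ is the sum of $(d-r-1)x$ and a complete series of degree $r+1$, and it embeds $Y$ as an elliptic normal curve.

Take a general marking on $Y$ and extend it to sections of the family. The map $\mathfrak g\to\bigoplus N_i$ depends only on the image points and the tangent lines at them. It is injective or surjective for $Y$ by Lemma \ref{base}(c), hence also for $f_t$ with $t\ne0$ small. Finally, $\mathfrak g\to H^0(f_t^*T)$ is injective because $f_t$ is nondegenerate, and it is bijective because $\nu=r(r+2)$. So $f_t$ has maximal rank.

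In case (iii), the pair $(d-1,g-1)$ has Brill--Noether number $\rho-1\ge0$. An example exists for it by induction on $g$, and Lemma \ref{two} turns it into one for $(d,g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\rho\ge0$. Put $m=n+k$, and consider the map
\[
e:M_C(d)\times C^n\longrightarrow(\Pee^r)^m
\]
which evaluates at $p_1,\dots,p_n,y_1,\dots,y_k$. By Kleiman's transversality theorem, the preimage of a general $\prod\Lambda_i\times\prod\Pi_j$ is empty or smooth of the expected dimension. So \eqref{ineq} is necessary.

For the converse, fix a general $f\in M_C(d)$. We first extend Proposition \ref{rank} to markings in which some points are fixed. Let $p$ be a general marking of length $m$, and put $E=E(f,p)$. For $J\subset\{1,\dots,m\}$, let $E_J\subset E$ be the sheaf of sections which vanish, as sections of $f^*T$, at $p_j$ for $j\in J$. We claim that
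\begin{equation}\label{mixed}
h^0(E_J)=\max\{\chi(E)-|J|,\,0\}.
\end{equation}
This is clear if $H^0(E)=0$. So assume $h^0(E)=\chi(E)>0$.

Evaluation at $p_j$ is a linear form $\theta_j:H^0(E)\to df(T_{p_j}C)$, and $H^0(E_J)$ is the common kernel of the $\theta_j$ with $j\in J$. Since $p$ is general in the irreducible variety $C^m$, the rank of these forms depends only on $|J|$. Call it $\varrho(|J|)$. If $\varrho(l+1)=\varrho(l)$, then any $l$ of the forms span all of them. Hence $\varrho(l)=\min\{l,\varrho(m)\}$ for every $l$. Larson's theorem \cite[Theorem 1.2]{La} states that, for a general Brill--Noether curve and a general effective divisor $D$, one of $H^0(f^*T(-D))$ and $H^1(f^*T(-D))$ vanishes. With $D=\sum p_j$ it gives $\varrho(m)=\min\{m,\chi(E)\}$, and \eqref{mixed} follows.

Now take $p_{n+j}=y_j$, and put $W=H^0(f^*T)$. Define spaces $Q_i$ and integers $c_i\le\dim Q_i$ by
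\[
Q_i=N_i,\quad c_i=\codim\Lambda_i-1\quad(i\le n),\qquad
Q_{n+j}=T_{f(y_j)},\quad c_{n+j}=\codim\Pi_j .
\]
Each $W\to Q_i$ is surjective, since $T$ is globally generated. We therefore regard $Q_i^*$ as a subspace of $W^*$. Apply \eqref{mixed} to the points indexed by a subset $A\subset\{1,\dots,m\}$. Together with \eqref{ineq}, this gives
\[
\dim\sum_{i\in A}Q_i^*=\min\Big\{\nu,\ \sum_{i\in A}\dim Q_i\Big\}\ge\sum_{i\in A}c_i .
\]
Rado's theorem \cite{Ra} says that one can choose independent vectors, one from each of a list of subspaces, if any $l$ members of the list span a space of dimension at least $l$. Apply it to the list in which $Q_i^*$ occurs $c_i$ times. We obtain quotients $Q_i\to Q_i'$ of dimension $c_i$ such that $W\to\bigoplus Q_i'$ is surjective. (Compare the passage from points to linear spaces in \cite{At}.)

For each $i\le m$, choose a linear space through $f(p_i)$ whose tangent space maps isomorphically onto the kernel of $Q_i\to Q'_i$. These spaces have the dimensions prescribed for the $\Lambda_i$ and $\Pi_j$, and $e$ is transverse to their product at $(f,p_1,\dots,p_n)$. By the implicit function theorem, the problem is solvable for all nearby linear spaces. The set of tuples of linear spaces for which it is solvable is constructible, so it contains a dense Zariski open set.
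\end{proof}

\begin{proof}[Proof of Theorem \ref{irr}]
Let $X$ be the variety of tuples $(f,p)$ in case (a), or $(C,f,p)$ in case (b), with $p_1,\dots,p_n$ distinct. It is irreducible. Put $B=(\Pee^r)^n$. We must show that $\ev:X\to B$ is dominant and that $\Cee(B)$ is algebraically closed in $\Cee(X)$. This statement for $n+1$ implies it for $n$, and $(r-1)(r+2)<\nu$. So we may assume $n\ge r+2$.

Consider the tuples $(f_1,c,p_3,\dots,p_n,\ell)$, where $f_1:C\to\Pee^r$ is nondegenerate of degree $d-1$ with $H^1(f_1^*T)=0$, the points $c,p_3,\dots,p_n\in C$ are distinct, and $\ell$ is a line through $f_1(c)$. In case (b) the curve $C$ varies as well. Such tuples exist because $\rho\ge r+1$. They map to
\[
B''=\{\text{lines in }\Pee^r\}\times(\Pee^r)^{n-2}.
\]
We claim that some irreducible component $X''$ of the space of tuples dominates $B''$. In case (a), the hypothesis $(r-1)n<\nu$ is equivalent to
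\[
(r-2)+(n-2)(r-1)\le\nu-(r+1),
\]
so the claim is Theorem \ref{main} in degree $d-1$. In case (b) we use \cite{LV} instead. It is proved there that, outside \eqref{exc}, Brill--Noether curves meet general linear spaces $\Lambda_i$ whenever $\sum(\codim\Lambda_i-1)\le\nu+3g-3$. We apply this in degree $d-1$.

Attach $\ell$ to $C$ at $c$, and mark two further distinct points $p_1,p_2$ on $\ell$. This gives an irreducible family $X'$ of $n$-pointed stable maps $\mu$ of degree $d$, and $X'$ dominates $B$. Its general member has no automorphisms, and $H^1(\mu^*T)=0$. So $\mu$ extends over every deformation of its pointed domain, and $\overline{\mathfrak M}_{g,n}(\Pee^r,d)\to\overline{\mathfrak M}_g$ is a smooth morphism of stacks at $\mu$. Moreover the node can be smoothed without changing $C$. Consequently, after shrinking $X$ and $X'$, there is a smooth irreducible variety $\overline X$ which contains $X$ as an open subset, contains $X'$, and carries the morphism $\ev$. In particular $\ev$ is dominant.

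Let $K$ be the algebraic closure of $\Cee(B)$ in $\Cee(X)$, and let $S\to B$ be the normalization of $B$ in $K$. Since $\overline X$ is normal, $\ev$ factors through a morphism $\overline X\to S$. Since $X'$ dominates $B$, it dominates $S$. So $K$ embeds in $\Cee(X')$ over $\Cee(B)$. If $t_1,t_2$ are coordinates for the positions of the two points on the line, then
\[
\Cee(B)=\Cee(B'')(t_1,t_2),\qquad \Cee(X')=\Cee(X'')(t_1,t_2).
\]
Hence $K\subset K''(t_1,t_2)$, where $K''$ is the algebraic closure of $\Cee(B'')$ in $\Cee(X'')$. It follows that $S\to B$ is unramified over the preimage of a dense open subset of $B''$ under
\[
\{q\in B:q_1\ne q_2\}\longrightarrow B'',\qquad q\longmapsto(\overline{q_1q_2},q_3,\dots,q_n).
\]
This map is smooth with irreducible fibers, and the locus $q_1=q_2$ has codimension $r\ge2$. So every irreducible branch divisor of $S\to B$ is the closure of a union of its fibers.

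Suppose there is such a divisor, and lift it to a hypersurface in $U^n$. The hypersurface is invariant under the substitutions $q_1\mapsto q_1+tq_2$. The argument applies to any ordered pair of indices, so it is invariant under $\mathrm{SL}_n$. But for $n\ge r+2$, the $n$-tuples which span $U$ form one orbit of $\mathrm{SL}_n$, and the complement has codimension $n-r\ge2$. This is a contradiction. By purity of the branch locus, $S\to B$ is \'etale. As $B$ is simply connected, $S=B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{every}]
By the last two paragraphs of the proof of Theorem \ref{main}, it suffices to show that a general point of $M_C^\circ(d)\times C^n$ has maximal rank for every $n$. Put $h=d-g-r$. If $n\le h$, start from the empty marking in degree $d-n$ and apply Lemma \ref{one} $n$ times. If $n>h$, the same lemma reduces us to degree $g+r$ and length $n-h$.

So by Lemma \ref{base}(a), maximal rank holds for all $n$ if $r\ge g+4$, and it holds for $n\ge d+6$ in any case. At $n=d+6$ we have $\chi(E)=2d-r(g+5)+6$. If this is nonnegative, then $H^1(E)=0$ for $n=d+6$, and therefore for all smaller $n$.
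\end{proof}

We close this section with two remarks. First, Proposition \ref{rank} says that the map from $n$-pointed Brill--Noether curves to $\mathfrak M_g\times(\Pee^r)^n$ is dominant or generically finite. So the Brill--Noether curves through $n$ general points, whenever they exist, vary in moduli as much as possible. They dominate $\mathfrak M_g$ if $(r-1)n\le\nu$, and their moduli map is generically finite otherwise.

Second, Theorem \ref{every} needs some hypothesis beyond $d\ge g+r$. Let $C$ be hyperelliptic, with pencil $A$ of degree two, and take $r=3$ and $d=g+3$. For $f\in M_C^\circ(d)$ and $L=f^*\Oh(1)$, we have $h^0(L\otimes A^{-1})\ge2$. Multiplying two pencils shows that $f(C)$ lies on a quadric. So these curves pass through at most nine general points, although $\nu=g+15$ predicts at least ten when $g\ge5$.

\section{Linearly normal curves and attaching lines}

It remains to prove the three lemmas quoted above. We first treat complete nonspecial linear series, and then show that maximal rank survives the addition of a line. Throughout, $P$ denotes the divisor $p_1+\dots+p_n$.

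\subsection{Linearly normal curves}

Fix any smooth curve $C$ of genus $g\ge1$. For integers $r,s\ge1$, put $n=r+s+2$. Let $\kappa(r,s)$ be the value of $h^0(E)$ for a general nonspecial map $C\to\Pee^r$ of degree $g+r$ and a general marking of length $n$. Here
\begin{equation}\label{chi}
\chi(E)=g+3-(r-1)(s-1).
\end{equation}
A general line bundle of degree $g+r$ is nonspecial and base point free, and it defines an immersion if $r\ge2$. Indeed, for $j\le r$, the bundles $L$ such that $\omega_C\otimes L^{-1}(jx)$ is effective for some $x$ depend on fewer than $g$ parameters.

The next lemma is a form of Goppa duality for the Gale transform; see \cite{EP}. The Gale transform was applied to other interpolation problems in \cite{LP}.

\begin{lemma}\label{gale}
We have $\kappa(r,s)=\kappa(s,r)$.
\end{lemma}

\begin{proof}
Let $\Omega_r$ be the irreducible variety of isomorphism classes of triples $(L,p,\epsilon)$. Here $L$ has degree $g+r$, the points $p_1,\dots,p_n$ are distinct, and $\epsilon_i:L_{p_i}\to\Cee$ are isomorphisms. For a general triple, $L$ is nonspecial and base point free, and $H^0(L(-P))=0$. So $\epsilon$ embeds $H^0(L)$ in $\Cee^n$. On this open set we obtain a map $\gamma_r$ to $\Gr(r+1,n)$.

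Let $V$ be in its image. Write a basis of $V$ as the rows of a matrix with columns $q_1,\dots,q_n$. A triple in $\gamma_r^{-1}(V)$ gives a basis of $H^0(L)$, hence a map $f$ with $f(p_i)=[q_i]$. Conversely, a nonspecial map with $f(p_i)=[q_i]$ gives $L=f^*\Oh(1)$, and the vectors $q_i$ give $\epsilon$. So the fibers of $\gamma_r$ are those of $\ev$. By generic smoothness, the general one has dimension $\kappa(r,s)$.

The bundle $L'=\omega_C(P)\otimes L^{-1}$ has degree $g+s$. Residues identify $L'_{p_i}$ with the dual of $L_{p_i}$. This gives an isomorphism $\Omega_r\cong\Omega_s$. By the residue theorem, $H^0(L)$ and $H^0(L')$ are orthogonal in $\Cee^n$, and for a general triple their dimensions add up to $n$. Thus $\gamma_r$ and $\gamma_s$ agree under the isomorphism $\Gr(r+1,n)\cong\Gr(s+1,n)$.
\end{proof}

\begin{lemma}\label{base}
Let $r\ge2$, let $C$ be any smooth curve of genus $g\ge1$, and let $(f,p)$ be general in $M_C^\circ(g+r)\times C^n$.
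\begin{enumerate}
\item[(a)] If $g\ge2$, then $(f,p)$ has maximal rank when $n\le r+3$, when $n\ge g+r+6$, and when $r\ge g+4$.
\item[(b)] If $g=2$, then $(f,p)$ has maximal rank for all $n$.
\item[(c)] If $g=1$, then $\mathfrak g\to\bigoplus N_i$ is injective or surjective for all $n$. This holds for every elliptic normal curve with a general marking.
\end{enumerate}
\end{lemma}

\begin{proof}
For a map to $\Pee^1$ of degree $g+1$, we have $E=f^*\Oh(2)$, so $\kappa(1,r)=g+3$. By Lemma \ref{gale}, $\kappa(r,1)=g+3$. Comparing with \eqref{chi}, we get $H^1(E)=0$ for $n=r+3$, and hence for $n\le r+3$. From now on $n=r+s+2$ with $s\ge2$.

Put $a=h^0(T_C)$. Since $f$ is an immersion, a section of $f^*T$ outside $H^0(T_C)$ is not tangent to the curve at a general point. So each additional general point lowers $h^0(E)$, until the value $a$ is reached. By symmetry, for $r,s\ge2$, raising either argument lowers $\kappa(r,s)$ until it equals $a$. Starting from $\kappa(r,1)=\kappa(s,1)=g+3$, we obtain
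\begin{equation}\label{bound}
\kappa(r,s)\le\max\{\,g+4-\max(r,s),\ a\,\}\qquad(r,s\ge2).
\end{equation}
This proves (a). If $\min(r,s)=2$, then $g+4-\max(r,s)=\chi(E)$, so $\kappa(r,s)=\max\{\chi(E),a\}$. It remains to treat $r,s\ge3$ when $g\le2$.

Let $g=2$. It suffices to show that $\kappa(3,3)=1$. Indeed, this is the value of \eqref{chi}, and it forces $\kappa(r,s)=0$ for all other $r,s\ge3$. So we must show that quintic models of $C$ pass through eight general points of $\Pee^3$.

Let $A$ be a base point free pencil of degree three. Together with $\omega_C$, it embeds $C$ as a quintic in a smooth quadric $Q=\Pee^1\times\Pee^1$. The bundle $T_Q|_C=\omega_C^2\oplus A^2$ has $h^1=0$ and $h^0=8$. Its sections inject into those of the line bundle $N_{C/Q}$, so eight general points impose independent conditions on them. Hence deformations of the map $C\to Q$ pass through eight general points of $Q$. Since eight general points of $\Pee^3$ lie on a smooth quadric, the translates of $Q^8$ under $\mathrm{PGL}_4$ are dense in $(\Pee^3)^8$. This proves (b).

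Let $g=1$. Then $a=1$ and $\kappa(3,2)=2$, so $\kappa(r,s)=1$ for all $r,s\ge3$. Thus $h^0(E)=\max\{\chi(E),1\}$ for every $n$. A nonzero vector field on $C$ moves the class of $f^*\Oh(1)$, so it does not lie in $\mathfrak g$. Counting dimensions gives $H^0(f^*T)=\mathfrak g\oplus H^0(T_C)$. The kernel of $\mathfrak g\to\bigoplus N_i$ therefore has dimension
\[
h^0(E)-1=\max\{\dim\mathfrak g-(r-1)n,\ 0\}.
\]
Any two elliptic normal embeddings of $C$ differ by a translation and a projective transformation. This proves (c).
\end{proof}

\begin{remark}
When $g\ge2$ and $(r-1)(s-1)=g+3$, the proof of Lemma \ref{gale} matches the solutions of two enumerative problems. For example, the number of genus two octics in $\Pee^6$ with fixed general complex structure through ten general points equals $N_{2,4}$, which is $14400$ by \cite{Z1,Z2}.
\end{remark}

\subsection{Attaching lines}

Degenerations to the union of a curve and a line meeting it once or twice are standard in this subject; see \cite{HH,ALY,La}. We control them by duality.

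Let $f$ be nondegenerate with $H^1(f^*T)=0$, and put
\[
\Phi=H^0(E^*\otimes\omega_C)=H^1(E)^*.
\]
An element $\phi\in\Phi$ is a section of $f^*T^*\otimes\omega_C(P)$ whose residue at $p_i$ lies in $N_i^*$. Up to a fixed sign, its value on the class of $(w_i)\in\bigoplus N_i$ is $\sum\langle\Res_{p_i}\phi,w_i\rangle$.

\begin{lemma}\label{one}
Let $C$ be any smooth curve, and suppose that $f\in M_C^\circ(d)$ has a marking of length $n$ of maximal rank. Then some $f'\in M_C^\circ(d+1)$ has a marking of length $n+1$ of maximal rank.
\end{lemma}

\begin{proof}
The new bundle $E'$ will have $\chi(E')=\chi(E)+2$. So it suffices to achieve
\begin{equation}\label{drop}
h^1(E')\le\max\{h^1(E)-2,\ 0\}.
\end{equation}
Put $L=f^*\Oh(1)$, and let $F\in H^0(L)\otimes U$ define $f$. The Euler sequence gives a surjection $L\otimes U\to f^*T$ whose kernel is generated by $F$. So each $\phi\in\Phi$ defines a linear map
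\[
U\longrightarrow H^0(\omega_C(P)\otimes L^{-1}),\qquad u\longmapsto\phi(u).
\]
If $\phi\ne0$, this map is nonzero. It cannot have rank one, since the relation $\phi(F)=0$ would then put $f(C)$ in a hyperplane.

We claim that for general $u$, the space $\Phi(u)=\{\phi(u):\phi\in\Phi\}$ has dimension at least $\delta=\min\{2,\dim\Phi\}$. Only the case $\delta=2$ needs proof. If the claim fails, there are independent $\phi_1,\phi_2$ with $\phi_2(u)=\lambda(u)\phi_1(u)$ for general $u$. For general $u,u'$ the sections $\phi_1(u),\phi_1(u')$ are independent, so $\lambda(u)=\lambda(u+u')=\lambda(u')$. Then $\phi_2$ is a multiple of $\phi_1$, a contradiction.

Fix such a $u$ with $[u]\notin f(C)$, and then a general $c\in C$. In characteristic zero, the divisor $2c$ imposes $\delta$ independent conditions on $\Phi(u)$. Since $L$ is nonspecial, it has a rational section $\eta$ with a simple pole at $c$ and no other pole. Put
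\[
f_t=[F+t\,\eta\,u].
\]
For small $t\ne0$, this is a nondegenerate map with hyperplane bundle $L(c)$. It satisfies $f_t(c)=[u]$, and $(p_1,\dots,p_n,c)$ is a marking of it. We show that \eqref{drop} holds for $f'=f_t$.

Let $y=(f,p)$, $c$ and $u$ vary in small neighborhoods, and choose $\eta$ to depend holomorphically on $(f,c)$. The map
\[
G(y,c,t,u)=(f_t(p_1),\dots,f_t(p_n))
\]
is holomorphic, also at $t=0$, where it equals $\ev(y)$. For $t\ne0$, the map $(G,[u])$ factors through the evaluation map on $M_C^\circ(d+1)\times C^{n+1}$. Its last component is a submersion in $u$ and does not depend on the other variables. Therefore $h^1(E')$ is at most the dimension of the cokernel of $dG$ in the variables $y,c,t$.

For $t\ne0$, the image of this differential is spanned by the image of $\partial_yG$ and the vectors $\partial_tG$ and $t^{-1}\partial_cG$. These extend holomorphically to $t=0$. There they become $d\ev$, $w(c)$ and $w'(c)$, where
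\[
w(c)=\big(\eta(p_i)u\big)_{i=1}^n\in\bigoplus T_{f(p_i)} .
\]
By the residue theorem, the value of $\phi$ on $w(c)$ is $\pm\Res_c(\eta\,\phi(u))$. In local frames this is $\phi(u)(c)$ multiplied by a nowhere vanishing function of $c$ that does not depend on $\phi$. So $\phi$ annihilates both $w(c)$ and $w'(c)$ exactly when $\phi(u)$ vanishes on $2c$. Hence these two vectors span a subspace of dimension $\delta$ in $H^1(E)$. Semicontinuity of rank now gives \eqref{drop}.
\end{proof}

\begin{lemma}\label{two}
Suppose that a nondegenerate map of degree $d$ from a smooth curve of genus $g$ has a marking of length $n$ of maximal rank. Then the same is true in degree $d+1$ and genus $g+1$.
\end{lemma}

\begin{proof}
Let $(C,f,p)$ be the given marked map. Choose general points $a,b\in C$, and let $\ell$ be the line through $f(a)$ and $f(b)$. Attach $\ell$ to $C$ at $a$ and $b$, obtaining $f_0:X_0\to\Pee^r$. We have
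\[
T|_\ell(-a-b)\cong\Oh\oplus\Oh(-1)^{r-1}.
\]
Hence $H^1(f_0^*T)=0$, and $f_0$ extends over every deformation of $X_0$.

Let $z_a,z_b$ be local coordinates on $C$ at $a,b$. Let $w$ be a coordinate on $\ell$ with a zero at $a$ and a pole at $b$, and put $\widetilde w=1/w$. For a constant $\lambda\ne0$, to be chosen below, let $\mathcal X$ be the smoothing of $X_0$ given at the two nodes by
\[
z_aw=t,\qquad z_b\widetilde w=\lambda t .
\]
Extend $f_0$ and the marking over $\mathcal X$. For small $t\ne0$, the map $f_t$ is nondegenerate of degree $d+1$ and genus $g+1$, and $H^1(f_t^*T)=0$. The sequence \eqref{seq} defines a vector bundle $\mathcal E$ on $\mathcal X$. Its restriction $E_0$ to $X_0$ fits into
\[
0\longrightarrow T|_\ell(-a-b)\longrightarrow E_0\longrightarrow E\longrightarrow0 .
\]
If $H^1(E)=0$, then $H^1(E_0)=0$, and we are done by semicontinuity.

Otherwise $H^0(E)=0$, and there is a nonzero $\phi\in\Phi$, which we may take to have been chosen before $a$ and $b$. Then $H^0(E_0)$ is spanned by the section $\zeta$ which is zero on $C$ and equals $w\partial_w=-\widetilde w\partial_{\widetilde w}$ on $\ell$.

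Suppose that $H^0(E_t)\ne0$ for general $t$. Then $\zeta$ extends to a section $\widetilde\zeta$ of $\mathcal E$. Since $\widetilde\zeta$ vanishes on $C$, the restriction $v=(\widetilde\zeta/t)|_C$ is a rational section of $E$, regular away from $a$ and $b$. Near $a$ the component $C$ is defined by $w=0$. So $\widetilde\zeta=w\zeta_1$, where $\zeta_1$ is regular and takes the value $\partial_w$ at the node. Thus $v=\zeta_1/z_a$ has principal part $\partial_w/z_a$ at $a$. In the same way it has principal part $-\lambda\,\partial_{\widetilde w}/z_b$ at $b$. The residue theorem for the differential $\langle\phi,v\rangle$ gives
\begin{equation}\label{res}
\Big\langle\frac{\phi}{dz_a}(a),\,\partial_w\Big\rangle
=\lambda\,\Big\langle\frac{\phi}{dz_b}(b),\,\partial_{\widetilde w}\Big\rangle .
\end{equation}
Since $a$ is general, $\phi(a)$ is a nonzero covector, and it defines a hyperplane through $f(a)$. Since $f$ is nondegenerate and $b$ is general, $f(b)$ is not in this hyperplane. So the left side of \eqref{res} is nonzero. Neither bracket depends on $\lambda$, and we may therefore choose $\lambda$ so that \eqref{res} fails. For this smoothing, $H^0(E_t)=0$ for general $t$.
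\end{proof}

\begin{thebibliography}{KQR}

\bibitem[At]{At} A. Atanasov, \emph{Interpolation and vector bundles on curves}, arXiv:1404.4892.

\bibitem[ALY]{ALY} A. Atanasov, E. Larson and D. Yang, \emph{Interpolation for normal bundles of general curves}, Mem. Amer. Math. Soc. 257 (2019).

\bibitem[CL]{CL} A. Cela and C. Lian, \emph{Interpolation for rational curves with secants}, arXiv:2607.01432.

\bibitem[EH1]{EH1} D. Eisenbud and J. Harris, \emph{Limit linear series: basic theory}, Invent. Math. 85 (1986).

\bibitem[EH2]{EH2} D. Eisenbud and J. Harris, \emph{Irreducibility and monodromy of some families of linear series}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).

\bibitem[EP]{EP} D. Eisenbud and S. Popescu, \emph{The projective geometry of the Gale transform}, J. Algebra 230 (2000).

\bibitem[FL]{FL} W. Fulton and R. Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. 146 (1981).

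\bibitem[Gi]{Gi} D. Gieseker, \emph{Stable curves and special divisors: Petri's conjecture}, Invent. Math. 66 (1982).

\bibitem[GH]{GH} P. Griffiths and J. Harris, \emph{On the variety of special linear systems on a general algebraic curve}, Duke Math. J. 47 (1980).

\bibitem[HH]{HH} R. Hartshorne and A. Hirschowitz, \emph{Smoothing algebraic space curves}, Lecture Notes in Math. 1124, Springer, 1985.

\bibitem[Io]{Io} E. Ionel, \emph{Genus 1 enumerative invariants in $\Pee^n$ with fixed $j$ invariant}, Duke Math. J. 94 (1998).

\bibitem[KQR]{KQR} S. Katz, Z. Qin and Y. Ruan, \emph{Composition law and nodal genus-$2$ curves in $\Pee^2$}, preprint (1996); published as \emph{Enumeration of nodal genus-$2$ plane curves with fixed complex structure}, J. Algebraic Geom. 7 (1998).

\bibitem[LP]{LP} A. Landesman and A. Patel, \emph{Interpolation in algebraic geometry}, arXiv:1605.01117.

\bibitem[La]{La} E. Larson, \emph{Interpolation for restricted tangent bundles of general curves}, Algebra Number Theory 10 (2016).

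\bibitem[LV]{LV} E. Larson and I. Vogt, \emph{Interpolation for Brill--Noether curves}, Forum Math. Pi 11 (2023).

\bibitem[Pa]{Pa} R. Pandharipande, \emph{Counting elliptic plane curves with fixed $j$-invariant}, Proc. Amer. Math. Soc. 125 (1997).

\bibitem[Ra]{Ra} R. Rado, \emph{A theorem on independence relations}, Quart. J. Math. 13 (1942).

\bibitem[RT]{RT} Y. Ruan and G. Tian, \emph{A mathematical theory of quantum cohomology}, J. Differential Geom. 42 (1995).

\bibitem[Z1]{Z1} A. Zinger, \emph{Completion of Katz--Qin--Ruan's enumeration of genus-two plane curves}, arXiv:math/0201216.

\bibitem[Z2]{Z2} A. Zinger, \emph{Enumeration of genus-two curves with a fixed complex structure in $\Pee^2$ and $\Pee^3$}, arXiv:math/0201254.

\bibitem[Z3]{Z3} A. Zinger, \emph{Enumeration of genus-three plane curves with a fixed complex structure}, arXiv:math/0203058.

\end{thebibliography}

\end{document}
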